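\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sdp}{\operatorname{sdp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\transp}{\mathsf{T}}

\begin{document}
\title{On the Fine-Grained Complexity of Semidefinite Programming:\\ Max-Cut and Doubly Nonnegative Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Goemans--Williamson relaxation of Max-Cut can be solved to constant accuracy in nearly linear time, but the known high-accuracy solvers are much slower.
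We show that no high-accuracy solver runs in nearly linear time unless the Orthogonal Vectors hypothesis fails.
Approximating the value of the relaxation to inverse-polynomial accuracy requires $m^{3/2-o(1)}$ time, even on unweighted graphs of bounded degree with $m$ edges.
A weaker form of the hypothesis, or the hardness of branching program satisfiability, already excludes the running time $m^{3/2-\Omega(1)}\log^{O(1)}(1/\eps)$ for accuracy $\eps$.
For sparse semidefinite programs whose matrix variable is also entrywise nonnegative, the exponent in our lower bounds rises to $2$.
\end{abstract}

\section{Introduction}

Semidefinite programming (SDP) is a basic tool in approximation algorithms and statistics.
Its best-known instance is the relaxation of Max-Cut studied by Goemans and Williamson~\cite{GW95}.
Algorithms for this relaxation fall into two groups.
First-order methods approximate its value within a factor $1+\eps$ in time $\tilde O(m)\cdot\mathrm{poly}(1/\eps)$ on a graph with $m$ edges~\cite{AK16,LP20}.
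Interior point methods depend on $\eps$ only through $\log(1/\eps)$, but they manipulate dense matrices and take more than quadratic time even on sparse graphs~\cite{HRVW96,JKLPS20}.
For Laplacian systems and for maximum flow, one algorithm achieves both high accuracy and almost linear time~\cite{ST14,CKLPPS22}.
It is natural to ask for the same here.

\begin{center}
\emph{Can the Max-Cut relaxation be solved to high accuracy in almost linear time?}
\end{center}

There is a well-known obstacle to giving a negative answer from a standard fine-grained hypothesis.
Convex programs come with primal and dual certificates.
If these can be checked in nearly linear time, then a deterministic reduction from Orthogonal Vectors (OV) that proves a superlinear lower bound also gives a subquadratic co-nondeterministic algorithm for OV~\cite{CGIMPS16}.
This applies to linear systems~\cite{BV21}, and to bounded linear programs at inverse-polynomial accuracy.
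Existing hardness results for such problems therefore assume that another problem in linear algebra is hard.

We answer the question negatively under the OV hypothesis.
The relaxation requires $m^{3/2-o(1)}$ time at inverse-polynomial accuracy, already for unweighted graphs of bounded degree.
To our knowledge, no superlinear lower bound from OV or from a satisfiability hypothesis was previously known for any class of explicitly given SDPs at this accuracy.
The obstacle does not apply because the optimal vectors of a graph with $m$ edges can be forced to span about $\sqrt m$ dimensions.
Checking such a solution in the obvious way takes about $m^{3/2}$ steps.

The idea of the reduction comes from the lower bounds of Backurs, Indyk and Schmidt for kernel methods~\cite{BIS17}.
They make a kernel matrix almost equal to the identity.
The optimal value of a convex program then depends, to first order, on a sum that is hard to compute, and they isolate this sum by subtracting the values of related programs.
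In their setting the large matrix is defined by the input.
Our input is sparse and explicit, so we apply the idea to the Gram matrix of the \emph{solution}.

Our bounds leave constant-accuracy solvers untouched.
They also do not determine the true exponent of the Max-Cut relaxation, which may exceed $3/2$.

\paragraph{Paper outline.}
Section~\ref{s:background} states the hypotheses, and Section~\ref{s:results} states the results.
Section~\ref{s:maxcut} derives the Max-Cut bounds from three lemmas and explains the ideas behind them.
Section~\ref{s:dnn} treats doubly nonnegative programs.
The appendices prove all lemmas in full.

\section{Background}\label{s:background}

\paragraph{Fine-grained complexity.}
Algorithms run on a word RAM with logarithmic word size and may be randomized with bounded error.
Logarithms are to base $2$.

\begin{definition}[Orthogonal Vectors]
The input consists of two lists $A,B$ of $n$ vectors in $\{0,1\}^d$.
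The task is to decide whether $\ip ab=0$ for some $a\in A$ and $b\in B$.
\end{definition}

We use three hypotheses.
\begin{itemize}
\item \emph{Low-dimensional OV.} For every $\zeta>0$ there is a $c$ such that OV with $d=c\log n$ cannot be solved in time $O(n^{2-\zeta})$.
\item \emph{Moderate-dimensional OV}~\cite{ABDN18}. There are no $\zeta,\delta>0$ such that OV with $d=n^\delta$ can be solved in time $O(n^{2-\zeta})$.
\item \emph{Branching program satisfiability} (compare~\cite{AHVW16}). There are no $\zeta,\delta>0$ such that satisfiability of deterministic branching programs with $\nu$ variables and $2^{\delta\nu}$ nodes can be decided in time $O(2^{(1-\zeta)\nu})$.
\end{itemize}
The first hypothesis implies the second.
It used to be derived from the Strong Exponential Time Hypothesis~\cite{Wil05}, which has recently been refuted (see~\cite{MIT26} for an account), so it is now an assumption in its own right.
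As far as we know, all three hypotheses are open.
The second and third follow from the hardness of CNF satisfiability with unbounded clause width, which the refutations leave open~\cite{MIT26}.

One intermediate problem covers all three.

\begin{definition}[Pair Acceptance]
The input consists of two lists $A,B$ of $n$ items, integers $T$ and $W$, and states $\sigma_{\rm start},\sigma_{\rm acc}\in[W]$.
Each step $i\in[T]$ belongs to one of the two lists, and for each item $u$ of that list we are given a map $f_{i,u}:[W]\to[W]$.
A pair $(a,b)\in A\times B$ is \emph{accepted} if applying $f_{i,a}$ or $f_{i,b}$, as appropriate, for $i=1,\dots,T$ takes $\sigma_{\rm start}$ to $\sigma_{\rm acc}$.
The task is to decide whether some pair is accepted.
\end{definition}

\begin{lemma}\label{l:pa}
Fix $\delta>0$.
For large $n$, each of the following problems reduces in time $\tilde O(nTW)$ to Pair Acceptance with $T,W\le n^\delta$:
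\begin{enumerate}
\item[(i)] OV with $d=c\log n$ for a constant $c$, in which case $T$ is bounded by a constant;
\item[(ii)] OV with $d=n^{\delta/2}$;
\item[(iii)] satisfiability of branching programs with $\nu$ variables and $2^{\delta\nu/3}$ nodes, where $n=2^{\lceil\nu/2\rceil}$.
\end{enumerate}
\end{lemma}

\section{Our contributions}\label{s:results}

\subsection{The Max-Cut relaxation}

\begin{definition}[Max-Cut relaxation]
For a simple graph $G=(V,E)$ with $m$ edges, let
\[
\sdp(G):=\max\ \sum_{\{u,v\}\in E}\frac{1-\ip{x_u}{x_v}}{2},
\]
where the maximum is over unit vectors $x_v$ in a Euclidean space of any dimension.
\end{definition}

Our main result concerns only the value $\sdp(G)$.
The algorithm need not output any vectors.

\begin{theorem}\label{t:poly}
Assume the low-dimensional OV hypothesis.
For every $\gamma>0$ there is a constant $C$ such that $\sdp(G)$ cannot be approximated within a factor $1+m^{-C}$ in time $O(m^{3/2-\gamma})$, even for unweighted graphs of maximum degree at most $4000$.
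\end{theorem}

It follows that the polynomial dependence of first-order methods on $1/\eps$ is necessary.

\begin{corollary}
Assume the low-dimensional OV hypothesis.
There is a constant $c_0>0$ such that $\sdp(G)$ cannot be approximated within a factor $1+\eps$ in time $O(m^{1.4}\eps^{-c_0})$.
\end{corollary}
\begin{proof}
Take $C$ from Theorem~\ref{t:poly} with $\gamma=0.05$, and put $c_0=0.05/C$.
\end{proof}

A weaker assumption suffices to exclude a polylogarithmic dependence.

\begin{theorem}\label{t:log}
Assume the moderate-dimensional OV hypothesis or the branching program satisfiability hypothesis.
There are no constants $\gamma,a>0$ such that $\sdp(G)$ can be approximated within a factor $1+\eps$ in time $O(m^{3/2-\gamma}\log^a(1/\eps))$ for all $\eps\le1/2$, even for unweighted graphs of maximum degree at most $4000$.
\end{theorem}

Both theorems apply in particular to general SDPs with $m$ nonzero coefficients.

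\subsection{Doubly nonnegative programs}

Many relaxations also require the entries of the matrix variable to be nonnegative.

\begin{definition}[Doubly nonnegative program]
The input consists of symmetric matrices $P_0,P_1,P_2,\dots$ and numbers $b_1,b_2,\dots$, with $m$ nonzero entries in total, each a rational number of $O(\log m)$ bits.
The program is
\[
\text{maximize } \ip{P_0}{X}\quad\text{subject to}\quad \ip{P_i}{X}=b_i\ \ (i\ge1),\qquad X\succeq0,\qquad X\ge0\text{ entrywise}.
\]
An \emph{$\eps$-estimate} is a number within $\eps$ of $\ip{P_0}{X}$ for some positive semidefinite, entrywise nonnegative $X$ that violates each equation by at most $\eps$.
\end{definition}

Any additive $\eps$-approximation of the optimal value is an $\eps$-estimate.

\begin{theorem}\label{t:dnn}
Under the hypothesis of Theorem~\ref{t:poly}, for every $\gamma>0$ there is a $C$ such that an $m^{-C}$-estimate of a feasible doubly nonnegative program cannot be computed in time $O(m^{2-\gamma})$.
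Under either hypothesis of Theorem~\ref{t:log}, there are no $\gamma,a>0$ such that an $\eps$-estimate can be computed in time $O(m^{2-\gamma}\log^a(1/\eps))$.
\end{theorem}

\subsection{Related work}

The lower bounds of~\cite{BIS17} concern programs defined by an $n\times n$ kernel matrix, which is much larger than the input.
For explicitly given convex programs, the closest results are reductions within linear algebra and optimization.
Bafna and Vyas~\cite{BV21} reduce rank computation to approximately solving linear systems, Kyng, Wang and Zhang~\cite{KWZ20} reduce linear systems to packing linear programs, and Ding, Kyng and Zhang~\cite{DKZ22} reduce linear programming to two-commodity flow.
These results give conditional lower bounds for general SDPs, but they start from the assumed hardness of rank, linear systems or linear programs, and they do not cover the Max-Cut relaxation.
Musco et al.~\cite{MNSUW18} reduce triangle detection to accurate approximation of spectral sums by way of a trace.
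Traces play a similar role for us.

The Max-Cut relaxation of a graph with $N$ vertices has an optimal solution of rank at most $\sqrt{2N}$~\cite{Bar95,Pat98}.
This bound underlies the Burer--Monteiro method~\cite{BM03}, one iteration of which costs $\Theta(m^{3/2})$ at this rank on a bounded-degree graph.
Our theorems say that no high-accuracy algorithm is polynomially faster than this single iteration.

Several ingredients of our proofs are classical.
Forcing high rank by prescribing the lengths of pairwise combinations of vectors is the standard way to build extreme correlation matrices~\cite{GPW90}.
Pinning down a configuration by a quadratic energy comes from rigidity theory~\cite{Con82}.
Appendix~\ref{a:trace} uses the convexity argument of Behrend~\cite{Beh46}, as Ruzsa and Szemer\'edi~\cite{RS78} did to exclude unwanted cycles.
It also uses interpolation along lines~\cite{BF90}, carried out in occupied memory as in the catalytic algorithms of Buhrman et al.~\cite{BCKLS14} and of Cook and Mertz~\cite{CM24}.

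\section{Overview of the hardness proof for the Max-Cut relaxation}\label{s:maxcut}

The reduction passes through two problems, which we define first.

An \emph{averaging circuit} has inputs $z_1,\dots,z_k$ followed by a sequence of gates.
Each gate computes $(\alpha u+\beta v)/2$, where $u,v$ are earlier nodes (possibly equal) and $\alpha,\beta\in\{-1,0,1\}$.
The circuit is \emph{monotone} if always $\alpha,\beta\ge0$.
Its \emph{size} is its number of nodes.
It has $k$ designated outputs, so it computes a map $z\mapsto Mz$ for some $k\times k$ matrix $M$.

For an integer matrix $Q$, the \emph{unit least squares} problem asks for
\[
\Phi(Q):=\min\ \sum_{\rho}\Big\|\sum_i Q_{\rho i}\,u_i\Big\|^2
\]
over unit vectors $u_i$ of any dimension.
We call the inner sums \emph{residuals}.
The matrix $Q$ is \emph{light} if its entries have absolute value at most $8$, every row has at most $6$ nonzeros, and every column has at most $3$.

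The proof rests on the next three lemmas.

\begin{lemma}\label{l:trace}
Fix an integer $r\ge2$ and $\theta\in\{2/3,1\}$, and put $\delta_r=1/(r(r+1)^2)$.
Given a Pair Acceptance instance with $T,W\le n^{\delta_r}$, we can construct in time $\tilde O(n^{2-\theta+7/r})$ a constant number of monotone averaging circuits with the following properties.
\begin{itemize}
\item Each circuit has size $O(n^{2-\theta+7/r}\log n)$ and $k$ inputs, where $n^\theta\le k=O(n^{\theta+7/r})$.
\item Each circuit computes a matrix $M$ such that $2^sM$ is integral, for a known $s=O(T\log n)$.
\item The integers $\tr(2^sM)$ determine the answer to the instance in time $\tilde O(T)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:rigid}
Given an integer $p\ge1$ and an averaging circuit of size $S$ with $k\ge2$ inputs that computes $M$, we can construct in nearly linear time a light matrix $Q$ with $\Theta(S+k^2+kp)$ columns such that
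\[
\Big|\frac{\Phi(Q)}{\kappa}-\|M\|_F^2\Big|\le O(S^6)\cdot2^{-p},\qquad\text{where }\kappa:=\frac{3}{4^{p+1}-1}.
\]
\end{lemma}

\begin{lemma}\label{l:graph}
Given a light matrix $Q$ with $N$ columns, we can construct in nearly linear time a simple graph $G$ with $\Theta(N)$ edges and maximum degree at most $4000$, together with a number $c_G$, such that $\sdp(G)=c_G-1500\,\Phi(Q)$.
\end{lemma}

\paragraph{Intuition for the trace.}
The trace of a product of sparse matrices is a weighted count of the closed walks in a layered graph.
A graph with about $n$ vertices per layer can have $n^2$ closed walks, one for each pair $(a,b)$, but a single vertex has no room to name both items.
We let the walk store a linear combination of the two indices, and guess small pieces of them whenever they are needed.
By convexity, the walk can close up only if all guesses agree.
To look up an entire item, the walk temporarily adds its index to the occupied memory and removes the effect of the old contents by interpolation.

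\paragraph{Intuition for the rigid frame.}
With about $k^2$ residuals we can force $k$ unit vectors to be orthonormal.
We feed these vectors into the circuit, using one residual per gate.
This evaluates the circuit on all $k$ basis vectors at once, and the squared lengths of the outputs add up to $\|M\|_F^2$.
We then pull every output towards the origin with a very weak spring of stiffness $\kappa$.
The Gram matrix of the inputs remains almost the identity, so the minimum energy is $\kappa\|M\|_F^2$ to first order.
As in~\cite{BIS17}, a difference of optimal values isolates the cross term:
\begin{equation}\label{e:polar}
\Big\|\frac{M+I}{2}\Big\|_F^2-\Big\|\frac{M-I}{2}\Big\|_F^2=\tr M .
\end{equation}
The choice $\theta=2/3$ balances the $k^2$ residuals of the frame against the size of the circuit.

\begin{proof}[Proof of Theorems~\ref{t:poly} and~\ref{t:log}]
We may assume $\gamma\le1/2$.
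Fix an integer $r\ge63/\gamma$.
Take a Pair Acceptance instance with $T,W\le n^\delta$, where $\delta\le\delta_r$, and apply Lemma~\ref{l:trace} with $\theta=2/3$.

Consider one of the resulting circuits.
By adding $k$ gates we obtain a circuit for $(M+I)/2$, and likewise one for $(M-I)/2$.
Apply Lemma~\ref{l:rigid} to both, choosing $p=s+O(\log n)$ so that the error is at most $2^{-s-4}$.
Then apply Lemma~\ref{l:graph}.
The two graphs have $m$ edges with $n\le m=O(n^{4/3+14/r})$ for large $n$.

Suppose we know their $\sdp$ values up to an additive error $\kappa2^{-s-4}$.
Then we know both terms on the left of~\eqref{e:polar} up to $2^{-s-3}$.
Hence we know the integer $\tr(2^sM)$ up to $1/4$, and rounding recovers it.
Since $\sdp(G)\le m$, it suffices to approximate $\sdp(G)$ within a factor $1+\eps$ for
\[
\eps=\kappa2^{-s-4}/m=n^{-O(T)} .
\]
Thus a constant number of calls to an approximation algorithm solves the instance, and taking medians keeps the error probability bounded.
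The remaining work takes time $\tilde O(n^{4/3+14/r})=O(n^{2-\gamma/2})$.
We also have
\begin{equation}\label{e:time}
m^{3/2-\gamma}=O\big(n^{2-4\gamma/3+21/r}\big)=O(n^{2-\gamma}).
\end{equation}

For Theorem~\ref{t:poly}, let $c$ be the constant that the hypothesis provides for $\zeta=\gamma/2$.
Apply Lemma~\ref{l:pa}(i) with $\delta=\delta_r$.
Then $T$ is bounded by a constant, so $\eps\ge m^{-C}$ for a constant $C$ that depends only on $\gamma$.
By~\eqref{e:time}, an $O(m^{3/2-\gamma})$-time algorithm for accuracy $m^{-C}$ would solve OV with $d=c\log n$ in time $O(n^{2-\gamma/2})$, a contradiction.

For Theorem~\ref{t:log}, take $\delta=\min\{\delta_r,\gamma/(6a)\}$.
Then $\log^a(1/\eps)=\tilde O(n^{\gamma/6})$.
By~\eqref{e:time}, the supposed algorithm solves Pair Acceptance with $T,W\le n^\delta$ in time $O(n^{2-\gamma/2})$.
By parts (ii) and (iii) of Lemma~\ref{l:pa}, this refutes both hypotheses.
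\end{proof}

\section{Hardness proof for doubly nonnegative programs}\label{s:dnn}

If all inner products are nonnegative, one equation on the sum of $k$ unit vectors forces them to be orthonormal.
The frame then costs $O(k)$ constraints instead of $k^2$, and we can take $\theta=1$.

\begin{proof}[Proof of Theorem~\ref{t:dnn}]
Choose $r$ and $\delta$ as in the previous proof, and apply Lemma~\ref{l:trace} with $\theta=1$.
Take one of the circuits.
Put $j=\lceil\log k\rceil$ and add a binary tree of gates whose root $w$ computes $2^{-j}\sum_iz_i$.
Let $S$ be the new size.

The variable $X$ is the Gram matrix of vectors indexed by the nodes.
We write $e_1,\dots,e_k$ for the input vectors and $o_1,\dots,o_k$ for the output vectors, and otherwise use the same letter for a node and its vector.
The equations are
\[
\|e_i\|^2=1\ \ (i\in[k]),\qquad \|w\|^2=k4^{-j},\qquad \|2g-\alpha u-\beta v\|^2=0\ \text{ for each gate }g=(\alpha u+\beta v)/2 .
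\]
The objective is $\sum_i\ip{o_i}{e_i}$.
The program has $m=\Theta(S)$ nonzeros.
It is feasible: take orthonormal $e_i$ and evaluate the circuit, which gives nonnegative inner products by monotonicity.

Now let $X$ be positive semidefinite and nonnegative, and suppose it violates each equation by at most $\eps\le S^{-2}$.
Put $\eta=\sqrt\eps$.
By Fact~\ref{f:error} in Appendix~\ref{a:prelim}, every node lies within $S\eta\le1$ of the corresponding linear combination of the $e_i$.
In particular, all vectors have length $O(1)$.
Applying this to $w$ gives $\|\sum_ie_i\|^2\le k+O(k^2S\eta)$, and therefore $\sum_{i\ne i'}\ip{e_i}{e_{i'}}=O(S^3\eta)$.
Each term of this sum is nonnegative.
So the Gram matrix of the $e_i$ is entrywise within $O(S^3\eta)$ of the identity.
The rows of $M$ have $\ell_1$ norm at most $1$, so the objective equals $\tr M\pm O(S^4\eta)$.

An $\eps$-estimate with a suitable $\eps=n^{-O(T)}$ thus determines $\tr(2^sM)$.
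Here $n\le m=O(n^{1+7/r}\log n)$, so $m^{2-\gamma}=\tilde O(n^{2-7\gamma/9})$.
Even with the extra factor $\log^a(1/\eps)=\tilde O(n^{\gamma/6})$, the total time is $O(n^{2-\gamma/2})$.
Both claims now follow from Lemma~\ref{l:pa} as before.
\end{proof}

\section{Conclusions}

Under the OV hypothesis, the Max-Cut relaxation has no high-accuracy solver that runs in almost linear time.
Neither large weights nor exponentially small errors are needed for this hardness.
The reduction uses only the large dimension of the optimal solution.

Two questions remain open.
The first is the true exponent for sparse graphs.
Because of the rank bound of~\cite{Bar95,Pat98}, forcing a larger dimension cannot take our argument beyond $3/2$.
The second is the best power of $1/\eps$ in a nearly linear time solver.
We show that it is positive, but our constant is not explicit, while the upper bound of~\cite{LP20} is $3.5$.

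\appendix

\section{Preliminaries}\label{a:prelim}

\begin{proof}[Proof of Lemma~\ref{l:pa}]
For OV, cut the coordinates into blocks of length $b$, padding with zeros.
The states are the vectors in $\{0,1\}^b$ and one dead state, which every map fixes.
The zero vector is both the start state and the accepting state.
Each block gets two steps.
The first belongs to $A$ and replaces a live state by the current block of the item.
The second belongs to $B$.
It sends a live state to zero if the state is orthogonal to the current block of the item, and to the dead state otherwise.
A pair is accepted exactly when it is orthogonal, and we have $T=2\lceil d/b\rceil$ and $W=2^b+1$.
Take $b=\lfloor\delta\log n\rfloor-1$ for (i) and $b=1$ for (ii).

For (iii), the lists are the assignments to the two halves of the variables, after adding a dummy variable if $\nu$ is odd.
The states are the $W$ nodes of the program, with the accepting sinks merged.
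There are $T=2W$ steps, which alternate between the lists.
In each step, a node that queries a variable of the current half follows the appropriate edge, and every other node stays in place.
After $T$ steps the computation has reached a sink.
\end{proof}

Each node $v$ of an averaging circuit computes a linear form $\sum_i\ell_{v,i}z_i$.
By induction, $\|\ell_v\|_1\le1$.

\begin{fact}\label{f:error}
Assign a vector to each node of an averaging circuit of size $S$, with $e_1,\dots,e_k$ at the inputs.
Suppose that $\|2g-\alpha u-\beta v\|\le\eta$ for every gate $g=(\alpha u+\beta v)/2$.
Then $\|v-\sum_i\ell_{v,i}e_i\|\le S\eta$ for every node $v$.
\end{fact}
\begin{proof}
The error is zero at the inputs.
At a gate it exceeds the larger of the errors at the two arguments by at most $\eta/2$.
\end{proof}

\begin{fact}\label{f:matrix}
Let $Y$ be a $k\times k$ matrix with entries in $\{0,\dots,q-1\}$, and put $b=\lceil\log q\rceil+\lceil\log k\rceil$.
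Then $2^{-b}Y$ is computed by a monotone averaging circuit of size $O((\mathrm{nnz}(Y)+k)\,b)$.
\end{fact}
\begin{proof}
Let $y=Y_{ij}$ have binary digits $y_0,y_1,\dots$, with the least significant digit first.
Starting from $u=0$, apply $u\leftarrow(u+y_lz_j)/2$ for $l=0,\dots,\lceil\log q\rceil-1$.
This gives $2^{-\lceil\log q\rceil}yz_j$.
Combine the terms of each row with a complete binary tree of depth $\lceil\log k\rceil$, omitting the subtrees that are identically zero.
An empty row uses one gate with $\alpha=\beta=0$.
\end{proof}

\begin{fact}\label{f:line}
Let $q>D+1$ be prime.
There are $c_1,\dots,c_{D+1}\in\F_q$ such that every polynomial $\varphi$ over $\F_q$ of total degree at most $D$ satisfies
$\sum_{\lambda=1}^{D+1}c_\lambda\,\varphi(w+\lambda\tau)=\varphi(w)$ for all points $w$ and $\tau$.
\end{fact}
\begin{proof}
The map $\lambda\mapsto\varphi(w+\lambda\tau)$ is a polynomial of degree at most $D$.
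Let the $c_\lambda$ be the Lagrange coefficients that recover its value at $0$.
\end{proof}

\section{Hardness for the trace of an averaging circuit}\label{a:trace}

In this appendix, hidden constants may depend on $r$.
We deduce Lemma~\ref{l:trace} from the following statement.

\begin{lemma}\label{l:walks}
Fix $r\ge2$.
Consider a Pair Acceptance instance whose lists have size $g=h^{r^2}$ for an integer $h\ge2$.
Let $q=O(Th)$ be a prime with $q>2r^2Th$, and put $N=g^{1+5/r}(TW)^{(r+1)^2}$.
In time $\tilde O(N)$ we can construct $k\times k$ matrices $Y_1,\dots,Y_\ell$ with entries in $\{0,\dots,q-1\}$ such that
\[
\tr(Y_1\cdots Y_\ell)\equiv\#\{\text{accepted pairs}\}\pmod q .
\]
Here $\ell=O(T)$ and $k\ge g$, and both $\ell k$ and the total number of nonzero entries are $O(N)$.
The numbers $k$ and $\ell$ depend only on $r,h,q,T,W$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:trace}]
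Let $h=\lceil n^{\theta/r^2}\rceil$, so that $n^\theta\le g=O(n^\theta)$ and $N=O(n^{\theta+7/r})$.
Split each list into $\lceil n/g\rceil$ groups of exactly $g$ items, repeating items where necessary.
This gives $J=\lceil n/g\rceil^2=O(n^{2-2\theta})$ smaller instances.
Let $Z$ be the total number of their accepted pairs.
The original instance has an accepted pair if and only if $Z>0$.
For large $n$ we have $Z\le Jg^2\le h^{4r^2}$.

Take the first $4r^2$ primes above $2r^2Th$.
By Bertrand's postulate they are all $O(Th)$.
Their product exceeds $Z$, so $Z=0$ if and only if each of them divides $Z$.

Fix one such prime $q$ and apply Lemma~\ref{l:walks} to all $J$ instances.
Let $Y$ be the sum of the $J$ matrix products, so that $\tr Y\equiv Z\pmod q$.
Compute each product by composing the circuits of Fact~\ref{f:matrix}, with the same $k$ inputs for all instances.
Then combine the $J$ results, coordinate by coordinate, with binary trees of depth $\lceil\log J\rceil$.
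The resulting monotone circuit computes $2^{-s}Y$ with
\[
s=\ell\big(\lceil\log q\rceil+\lceil\log k\rceil\big)+\lceil\log J\rceil=O(T\log n).
\]
Its size is $O(JN\log n)=O(n^{2-\theta+7/r}\log n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:walks}]
Put
\[
H=\{0,\dots,h-1\}^r,\qquad L=2T,\qquad D=r^2(h-1),\qquad R=rLh^2 .
\]
We view $H$ as a subset of both $\Z^r$ and $\F_q^r$, and we take squared norms of its elements in $\Z$.
Index each list by $H^r$.
For a step $i$ and states $\sigma,\sigma'$, consider the function on $H^r$ that equals $1$ at $u$ if $f_{i,u}(\sigma)=\sigma'$, and equals $0$ otherwise.
Let $\varphi_{i,\sigma,\sigma'}$ be its extension to a polynomial on $\F_q^{r^2}$ of degree less than $h$ in each variable.
Its total degree is at most $D$.
Let $c_\lambda$ be the coefficients from Fact~\ref{f:line}.

\paragraph{The matrices.}
Rows and columns are indexed by \emph{configurations}, which consist of
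\[
U_0,U_1,\dots,U_r\in\F_q^r,\qquad E_1,\dots,E_r\in\Z/R\Z,\qquad \lambda\in\{1,\dots,D+1\},\qquad\sigma\in[W].
\]
We describe a program that acts on configurations and makes guesses.
Each instruction defines one matrix, whose $(\xi,\xi')$ entry is the weight of the move from $\xi$ to $\xi'$, or $0$ if there is no such move.
A move has weight $1$ unless we say otherwise.
Weights in $\F_q$ are represented in $\{0,\dots,q-1\}$.

During round $i$ of the program, the operation $\mathrm{Read}(j,t)$ does the following.
It guesses $v\in H$.
It sets $w=U_j-(t-1)v$ if step $i$ belongs to $A$, and $w=v$ if step $i$ belongs to $B$.
It then updates $U_j\leftarrow U_j+v$ and $E_j\leftarrow E_j+\|v\|^2$.
The value $w$ is used within the same instruction and is not stored.

\begin{enumerate}
\item Require $U_0=0$, $U_1,\dots,U_r\in H$, $E_1=\dots=E_r=0$, $\lambda=1$ and $\sigma=\sigma_{\rm start}$. (If a requirement fails, there is no move.)
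\item For the rounds $i=1,\dots,T$:
 \begin{enumerate}
 \item Guess a new value of $\lambda$, with weight $c_\lambda$.
 \item For $j=1,\dots,r$, one instruction each: perform $\mathrm{Read}(j,2i-1)$ and set $U_{j-1}\leftarrow\lambda U_{j-1}+w$.
 \item Guess $\sigma'\in[W]$, with weight $\varphi_{i,\sigma,\sigma'}(U_0,\dots,U_{r-1})$, and set $\sigma\leftarrow\sigma'$.
 \item For $j=r,\dots,1$, one instruction each: perform $\mathrm{Read}(j,2i)$ and set $U_{j-1}\leftarrow\lambda^{-1}(U_{j-1}-w)$.
 \end{enumerate}
\item For $j=1,\dots,r$, one instruction each: guess $y_j\in H$ and set $U_j\leftarrow U_j-Ly_j$ and $E_j\leftarrow E_j-L\|y_j\|^2$.
\item Require $\sigma=\sigma_{\rm acc}$. Set $\sigma\leftarrow\sigma_{\rm start}$ and $\lambda\leftarrow1$.
\end{enumerate}
Different guesses in one instruction lead to different configurations.
So the trace of the product is the sum, over all runs that end in their initial configuration, of the product of the weights.
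We call these runs \emph{closed}.

\paragraph{Closed runs have consistent guesses.}
Fix a closed run.
Let $x_j\in H$ be the initial value of $U_j$, let $v_{j,t}$ be the guess made by $\mathrm{Read}(j,t)$, and let $y_j$ be the guess in line~3.
We prove the following for $j=r,r-1,\dots,1$.
\begin{quote}
$(*_j)$\quad For every $t\in[L]$ we have $v_{j,t}=y_j$, and $U_j=x_j+(t-1)y_j$ just before $\mathrm{Read}(j,t)$.
\end{quote}
Note that $(*_j)$ implies that $\mathrm{Read}(j,t)$ returns $w=x_j$ in the rounds of $A$ and $w=y_j$ in the rounds of $B$.

Apart from the reads of $U_j$ and line~3, only the instructions with index $j+1$ in lines 2(b) and 2(d) change $U_j$.
For $j=r$ there are no such instructions.
For $j<r$, statement $(*_{j+1})$ shows that the two such instructions in a round use the same $w$.
They also use the same $\lambda$, and $U_j$ is neither changed nor subject to a Read operation between them.
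Hence the second undoes the first.
In both cases $U_j=x_j+\sum_{t'<t}v_{j,t'}$ just before $\mathrm{Read}(j,t)$, and the final value of $U_j$ is $x_j+\sum_tv_{j,t}-Ly_j$.
Since the run is closed,
\[
\sum_{t=1}^Lv_{j,t}\equiv Ly_j\pmod q,\qquad \sum_{t=1}^L\|v_{j,t}\|^2\equiv L\|y_j\|^2\pmod R .
\]
In the first congruence, every coordinate of both sides lies in $[0,q)$.
In the second, both sides lie in $[0,R)$.
So both congruences are equalities over $\Z$, and
\[
\sum_t\|v_{j,t}-y_j\|^2=\sum_t\|v_{j,t}\|^2-2\Big\langle\sum_tv_{j,t},\,y_j\Big\rangle+L\|y_j\|^2=0 .
\]
This proves $(*_j)$.

Conversely, choose $x,y\in H^r$, values $\lambda_1,\dots,\lambda_T$ for line 2(a), and states $\sigma_1,\dots,\sigma_T$ for line 2(c) with $\sigma_T=\sigma_{\rm acc}$.
Start from the configuration allowed by line~1 with $U_j=x_j$, and always guess $y_j$ for index $j$.
The same downward induction shows that $(*_j)$ holds for all $j$ and that line 2(d) always undoes line 2(b), also for $U_0$.
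Therefore this run is closed.
Thus the closed runs correspond bijectively to these choices, if we allow moves of weight zero in lines 2(a) and 2(c).

\paragraph{The total weight.}
Put $\sigma_0=\sigma_{\rm start}$.
Let $w^{(i)}=x$ if step $i$ belongs to $A$, and $w^{(i)}=y$ otherwise.
At line 2(c) of round $i$ we have $(U_0,\dots,U_{r-1})=w^{(i)}+\lambda_i\tau^{(i)}$, where
\[
\tau^{(i)}=\big(0,\ x_1+(2i-1)y_1,\ \dots,\ x_{r-1}+(2i-1)y_{r-1}\big).
\]
The point $\tau^{(i)}$ does not depend on $\lambda_1,\dots,\lambda_T$.
For fixed $x$, $y$ and states, Fact~\ref{f:line} therefore gives, in $\F_q$,
\[
\sum_{\lambda_1,\dots,\lambda_T}\ \prod_{i=1}^Tc_{\lambda_i}\,\varphi_{i,\sigma_{i-1},\sigma_i}\big(w^{(i)}+\lambda_i\tau^{(i)}\big)=\prod_{i=1}^T\varphi_{i,\sigma_{i-1},\sigma_i}\big(w^{(i)}\big).
\]
Summing over the states gives $1$ if the pair $(x,y)$ is accepted and $0$ otherwise.
Summing over $x$ and $y$ proves the congruence in the lemma.

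\paragraph{Size and running time.}
There are $\ell=2+r+T(2r+2)$ instructions.
The number of configurations is
\[
k=q^{r(r+1)}R^r(D+1)W=O\big(h^{r^2+3r+1}\,T^{r^2+2r}\,W\big),
\]
and clearly $k\ge g$.
Each row of each matrix has at most $\max\{h^r,D+1,W\}=O(h^rW)$ nonzeros.
So both $\ell k$ and the total number of nonzeros are $O(h^{r^2+4r+1}T^{(r+1)^2}W^2)=O(N)$.
Each of the $TW^2$ polynomials can be tabulated on $\F_q^{r^2}$ with $O(q^{r^2}h)$ field operations, by interpolating one variable at a time.
This is $O(N)$ operations in total.
After that, each nonzero entry takes $O(1)$ operations to produce.
\end{proof}

\section{Hardness for unit least squares}\label{a:rigid}

We first show how to build a weak spring from small integer coefficients.

\begin{lemma}\label{l:spring}
Let $\kappa=3/(4^{p+1}-1)$.
For every vector $v_0$,
\[
\min_{v_1,\dots,v_p}\ \Big(\|v_p\|^2+\sum_{l=1}^p\|2v_l-v_{l-1}\|^2\Big)=\kappa\|v_0\|^2 ,
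\]
and the minimum is attained by vectors of length at most $\|v_0\|$.
\end{lemma}
\begin{proof}
Put $\rho_l=2v_l-v_{l-1}$.
Then $2^{-p}v_0=v_p-\sum_l2^{-(p-l+1)}\rho_l$.
The squares of the coefficients on the right add up to $1+\sum_{j=1}^p4^{-j}=4^{-p}/\kappa$, so Cauchy--Schwarz gives the lower bound.
Equality holds for $v_p=2^p\kappa v_0$ and $\rho_l=-2^{-(p-l+1)}v_p$.
For this choice, $v_{l-1}=2v_l-\rho_l$ shows that $v_p,v_{p-1},\dots,v_0$ are increasing positive multiples of $v_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:rigid}]
For each pair $i<j$, add three gates, the last of which is a node $g_{ij}$ that computes
\[
\frac12\Big(z_j+\frac12\Big(z_i+\frac{z_i}{2}\Big)\Big)=\frac{3z_i+4z_j}{8}.
\]
A \emph{use} of a node is a gate that reads it, a designation as an output, or a designation as some $g_{ij}$.
Distribute the uses of each node along a chain of copies, where a copy of $v$ is the gate $(v+v)/2$.
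Afterwards each node has at most two uses, and the circuit has size $S'=\Theta(S+k^2)=O(S^2)$.

\paragraph{The instance.}
Each input gets a unit vector $e_i$, and each pair $i<j$ gets a unit vector $w_{ij}$.
Each gate gets a \emph{free} vector, by which we mean the sum of two new unit vectors.
Each output $o$ gets $p$ further free vectors $v_1,\dots,v_p$.
There are three kinds of residuals:
\begin{enumerate}
\item $2g-\alpha u-\beta v$, for each gate $g=(\alpha u+\beta v)/2$;
\item $5w_{ij}-8g_{ij}$, for each pair $i<j$;
\item the $p+1$ residuals of Lemma~\ref{l:spring} with $v_0=o$, for each output $o$.
\end{enumerate}
Each residual involves at most six unit vectors, with coefficients of absolute value at most $8$.
Each unit vector occurs in at most three residuals.
So the matrix $Q$ is light, and it has $\Theta(S'+kp)$ columns.
Write $F=\|M\|_F^2=\sum_o\|\ell_o\|_2^2$, and note that $F\le k\le S'$.

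\paragraph{Upper bound.}
Let the $e_i$ be orthonormal, put $w_{ij}=(3e_i+4e_j)/5$, and give each gate $v$ the vector $\sum_i\ell_{v,i}e_i$.
Choose the vectors of each spring as in Lemma~\ref{l:spring}.
All free vectors then have length at most $1$.
Since $k\ge2$, each of them is indeed a sum of two unit vectors.
The residuals of the first two kinds vanish, and therefore $\Phi(Q)\le\kappa F$.

\paragraph{Lower bound.}
Take an optimal solution.
By the upper bound, each residual has length at most
\[
\eta:=\sqrt{\kappa S'}\le2^{-p}\sqrt{S'} .
\]
For a node $v$ write $\bar v=\sum_i\ell_{v,i}e_i$.
Then $\|\bar v\|\le1$, and $\|v-\bar v\|\le S'\eta$ by Fact~\ref{f:error}.
The residual for the pair $i<j$ now gives $\big|\,\|3e_i+4e_j\|-5\,\big|\le9S'\eta$.
Since $\|3e_i+4e_j\|\le7$,
\[
24\,|\ip{e_i}{e_j}|=\big|\,\|3e_i+4e_j\|^2-25\,\big|\le12\cdot9S'\eta .
\]
So the Gram matrix of the $e_i$ is entrywise within $5S'\eta$ of the identity.
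For each output $o$, the bound $\|\ell_o\|_1\le1$ then gives
\[
\|o\|^2\ge\|\bar o\|^2-2S'\eta\ge\|\ell_o\|_2^2-7S'\eta .
\]
By Lemma~\ref{l:spring}, the residuals of the third kind alone contribute at least $\kappa\sum_o\|o\|^2$.
Hence
\[
F\ \ge\ \frac{\Phi(Q)}{\kappa}\ \ge\ F-7kS'\eta\ \ge\ F-7(S')^3\,2^{-p}. \qedhere
\]
\end{proof}

\section{Hardness for unweighted graphs}\label{a:graph}

\begin{proof}[Proof of Lemma~\ref{l:graph}]
Let $P=Q^\transp Q$.
Expanding the squares gives
\[
\Phi(Q)=\tr P+2\Psi,\qquad\text{where}\quad\Psi:=\min\sum_{i<j}P_{ij}\ip{u_i}{u_j}
\]
and the minimum is over unit vectors.
Since $Q$ is light, $\sum_{j\ne i}|P_{ij}|\le3\cdot5\cdot8^2\le1000$ for every $i$.

\paragraph{The graph.}
Put $t=3000$.
For each column $i$, create two sets $V_i^+$ and $V_i^-$ of $t$ vertices each, and join them completely.
Write $V_i=V_i^+\cup V_i^-$.
For each $i<j$, add two $|P_{ij}|$-regular bipartite graphs (circulant ones, say):
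\begin{itemize}
\item if $P_{ij}>0$, between $V_i^+$ and $V_j^+$ and between $V_i^-$ and $V_j^-$;
\item if $P_{ij}<0$, between $V_i^+$ and $V_j^-$ and between $V_i^-$ and $V_j^+$.
\end{itemize}
The graph is simple, has $\Theta(N)$ edges, and has maximum degree at most $t+1000=4000$.

Let $\Gamma$ be the minimum of $\sum_{\{v,w\}\in E}\ip{x_v}{x_w}$ over unit vectors, so that $\sdp(G)=(|E|-\Gamma)/2$.
We claim that
\begin{equation}\label{e:gamma}
\Gamma=-Nt^2+2t\Psi .
\end{equation}
This gives the lemma with $c_G=(|E|+Nt^2+t\tr P)/2$.

Substitute $y_v=x_v$ on each $V_i^+$ and $y_v=-x_v$ on each $V_i^-$.
An edge $\{v,w\}$ inside $V_i$ then contributes $-\ip{y_v}{y_w}$.
An edge between $V_i$ and $V_j$ contributes $\operatorname{sign}(P_{ij})\ip{y_v}{y_w}$.
Setting $y_v=u_i$ for all $v\in V_i$ proves that $\Gamma$ is at most the right side of~\eqref{e:gamma}.

\paragraph{The reverse inequality.}
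Take arbitrary unit vectors $y_v$.
Let $\mu_i^+$, $\mu_i^-$ and $\mu_i$ be their means over $V_i^+$, $V_i^-$ and $V_i$.
Put $d_i=1-\|\mu_i\|^2$, which is the mean of $\|y_v-\mu_i\|^2$ over $V_i$.
Choose a unit vector $u_i$ with $\mu_i=\|\mu_i\|u_i$.

The edges inside $V_i$ contribute
\[
-t^2\ip{\mu_i^+}{\mu_i^-}\ge-t^2\|\mu_i\|^2=-t^2+t^2d_i .
\]
The edges between $V_i$ and $V_j$ form a $|P_{ij}|$-regular bipartite graph with $2t$ vertices on each side.
By regularity, the sum of $\ip{y_v}{y_w}$ over these edges equals
\[
2t|P_{ij}|\ip{\mu_i}{\mu_j}+\sum_{\{v,w\}}\ip{y_v-\mu_i}{y_w-\mu_j}.
\]
The inequality $|\ip ab|\le(\|a\|^2+\|b\|^2)/2$ bounds the last sum by $t|P_{ij}|(d_i+d_j)$ in absolute value.
Moreover,
\[
|\ip{\mu_i}{\mu_j}-\ip{u_i}{u_j}|\le1-\|\mu_i\|\,\|\mu_j\|\le d_i+d_j .
\]
So these edges contribute at least $2tP_{ij}\ip{u_i}{u_j}-3t|P_{ij}|(d_i+d_j)$.
Adding all contributions, the total is at least
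\[
-Nt^2+2t\sum_{i<j}P_{ij}\ip{u_i}{u_j}+\sum_i\big(t^2-3000\,t\big)d_i\ \ge\ -Nt^2+2t\Psi .
\]
This proves~\eqref{e:gamma}.
\end{proof}

\end{document}
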